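\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[left=2.3cm,top=3.3cm,right=2.3cm,bottom=2.7cm]{geometry}

\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SGr}{SGr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}

\begin{document}
\title[Degrees of syzygies of homogeneous varieties]{The degrees of the syzygies of Grassmannians and of other rational homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
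We determine the degrees of the $p$-th syzygies of the Pl\"ucker ideal of $\Gr(k,n)$ when $n$ is large with respect to $p$. For every Grassmannian, the $q$-th row of the Betti table is zero before the column $q(q+1)/2$, and for $q\geq 5$ we compute the entry in this column as a representation. The same optimal vanishing holds for every ample line bundle of non-spin weight on every rational homogeneous variety of type $A$, $B$, $C$, $D$, or $G_2$. We also treat spin weights and the exceptional Hermitian symmetric spaces.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\C$. Let $L$ be a very ample line bundle on a projective variety $X$. Its section ring $R_L$ is a module over the polynomial ring $S_L=\Sym H^0(X,L)$, and the Koszul group
$$K_{p,q}(X,L)=\Tor_p^{S_L}(R_L,\C)_{p+q}$$
is the space of minimal $p$-th syzygies of degree $p+q$. It sits in the $p$-th column and the $q$-th row of the Betti table. A projectively normal line bundle satisfies Property $(N_p)$ if $K_{i,q}=0$ for $i\leq p$ and $q\geq 2$.

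Fulton asked for a description of these syzygies by representation theory when $X=G/P$ is rational homogeneous (see \cite[Problem 4.5]{EL}). Manivel \cite{Man} proved that on a flag variety of type $A$, the $p$-th power of an ample line bundle satisfies $(N_p)$. Jiang \cite{J} obtained statements of this kind in types $B$, $C$, $D$, and $G_2$, and Bruns, Conca and R\"omer \cite{BCR} did so for Veronese subrings of Koszul algebras. For a given line bundle, these theorems only concern the first few columns of the Betti table.

In order to know the degrees of the later syzygies, one has to know where each row begins. This can be read off from the complete resolutions of $\mathbb P^a\times\mathbb P^b$, of quadratic Veronese varieties and of $\Gr(2,n)$ (see \cite{Las, JPW} and \cite[Chapter 6]{W}). Oeding, Raicu and Sam \cite{ORS} gave bounds for all Segre varieties, which are sharp for products of lines, and Ein and Lazarsfeld \cite{EL2} proposed an answer for Veronese varieties. For other homogeneous varieties, and already for general Grassmannians, the only bounds we know in the literature are linear. For instance $K_{p,q}=0$ for $p<q$, because $R_L$ is a Koszul algebra (see \cite{ACI, GKR}).

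Our first result concerns Grassmannians. We write $S^{\alpha}W$ for a Schur power of $W$, and $a^r$ for a string of $r$ entries equal to $a$.

\begin{theo}\label{grass}
Let $W=\C^n$ and let $X=\Gr(k,n)$ with $2\leq k\leq n-k$. Let $L$ be the Pl\"ucker line bundle, so that $H^0(X,L)=\wedge^kW$.
\begin{itemize}
\item[(1)] We have $K_{p,q}(X,L)=0$ for $p<\binom{q+1}{2}$.
\item[(2)] If $q\geq 5$ and $p=\binom{q+1}{2}$, then
$$K_{p,q}(X,L)\simeq S^{((p+q)^{k-2},\,q^{q+3})}W\oplus S^{((p+q)^{k-q-1},\,p^{q+3})}W,$$
where the first summand is omitted if $q\geq n-k$ and the second is omitted if $q\geq k$.
\item[(3)] For $1\leq p\leq \binom{n-k}{2}$, the largest degree of a minimal $p$-th syzygy is exactly
$$p+\Big\lfloor\frac{\sqrt{8p+1}-1}{2}\Big\rfloor.$$
If moreover $p<n-k$, every degree from $p+1$ up to this one occurs.
\end{itemize}
\end{theo}

The two summands in (2) come from the two families of sub-Grassmannians isomorphic to $\Gr(2,q+3)$. The formula fails for $q=4$ (see Remark \ref{sporadic}).

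The vanishing in (1) holds much more generally. Let $\lambda=\sum a_i\omega_i$ be a dominant weight. We call it a \emph{spin weight} if $a_n$ is odd on some simple factor of type $B_n$, or if $a_{n-1}+a_n$ is odd on some simple factor of type $D_n$.

\begin{theo}\label{classical}
Let $G$ be a semisimple group whose simple factors are of type $A$, $B$, $C$, $D$, or $G_2$. Let $L$ be any ample line bundle on $X=G/P$ and let $\lambda$ be its weight.
\begin{itemize}
\item[(1)] If $\lambda$ is not a spin weight, then $K_{p,q}(X,L)=0$ for $p<\binom{q+1}{2}$.
\item[(2)] In all cases, $K_{p,q}(X,L)=0$ for $p<q(q+2)/3$.
\item[(3)] If the Dynkin diagram contains a subdiagram of type $A_{q+2}$ on which $\lambda$ restricts to $\omega_2$, then $K_{p,q}(X,L)\neq 0$ for $p=\binom{q+1}{2}$.
\end{itemize}
Statements $(1)$ and $(2)$ also hold for all Schubert varieties in $X$.
\end{theo}

For example, the $q$-th row of a symplectic or orthogonal Grassmannian of $k$-planes begins exactly at the column $\binom{q+1}{2}$, provided that $k\geq 2$ and the rank is large. The bound in (2) is one of a series.

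\begin{theo}\label{hermitian}
Let $X$ be a Lagrangian Grassmannian, a spinor variety, the Cayley plane $E_6/P_1$, or the Freudenthal variety $E_7/P_7$, and let $c=3,6,8$, or $10$ respectively. For every ample line bundle $L$ on $X$,
$$K_{p,q}(X,L)=0\quad\text{for}\quad p<\frac{q(2q+c-2)}{c}.$$
Each of the four bounds is attained in an example.
\end{theo}

These results answer only a part of Fulton's question. We do not treat the other exceptional varieties. Nor do we find the largest $p$ for which a high power of $L$ satisfies $(N_p)$, a problem which contains the Ottaviani--Paoletti conjecture (see \cite{Vu}).

We study harmonic Koszul cycles instead of kernel bundles. The use of Laplacians for such vanishing theorems goes back to Kostant \cite{K1} and Garland \cite{Gar}; Friedman and Hanlon \cite{FH} applied it to the complexes attached to $\mathbb P^a\times \mathbb P^b$. Compressed exchange operators, like the operator $T$ below, were also used by Vu \cite{Vu} for Veronese varieties. In Section 2 we compute the spectrum of $T$ for all Schur powers of the quotient bundle of a Grassmannian. Section 3 reduces Theorem \ref{classical} to products of ordinary and isotropic Grassmannians. As in \cite{J}, we handle the latter by Koszul resolutions and plethysm, in Section 4. The theorems are proved in Section 5, where we also classify the harmonic cycles for which our estimate is an equality.

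\section{Grassmannians}

\subsection{Harmonic cycles}

For a graded module $N$ over $\Sym V$, the group $K_{p,m}(N)$ is the homology of the Koszul complex
$$\wedge^{p+1}V\otimes N_{m-1}\rightarrow \wedge^pV\otimes N_m\rightarrow \wedge^{p-1}V\otimes N_{m+1}.$$
Let $G$ be a connected reductive group. We write $V_{\lambda}$ for the irreducible representation of highest weight $\lambda$, realized as the space of sections of a line bundle on $G/B$. For dominant weights $\lambda$ and $\mu$, put
$$R(\lambda;\mu)=\bigoplus_{m\geq 0}V_{m\lambda+\mu},\qquad R(\lambda)=R(\lambda;0).$$
Then $R(\lambda)$ is the section ring of the line bundle of weight $\lambda$ and $R(\lambda;\mu)$ is a module over it. Up to nonzero scalars, the multiplication maps are the projections onto the Cartan components. All representations are given Hermitian products invariant under a maximal compact subgroup.

Let $V=V_{\lambda}$, let $N$ be a shift of $R(\lambda;\mu)$, and assume that $N_{m-1}\neq 0$. We identify $N_m$ with the Cartan component of $V\otimes N_{m-1}$, so that
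$$V\otimes N_m\subset V\otimes V\otimes N_{m-1}.$$
Let $T$ be the endomorphism of $V\otimes N_m$ which exchanges the two copies of $V$ and then projects orthogonally to $V\otimes N_m$. It is self-adjoint and equivariant. It fixes the product of the highest weight vectors, so it is the identity on the Cartan component. We call its eigenvalues on the other components \emph{non-Cartan eigenvalues}. On $V^{\otimes p}\otimes N_m$, we write $T_i$ for $T$ acting on the $i$-th copy of $V$ and on $N_m$.

Let $\cH\subset \wedge^pV\otimes N_m\subset V^{\otimes p}\otimes N_m$ be the space of cycles which are orthogonal to all boundaries. It is isomorphic to $K_{p,m}(N)$ as a representation.

\begin{lem}\label{harmonic}
Let $z\in\cH$. For each $i$, the projection of $z$ to the Cartan component of the $i$-th copy of $V$ and $N_m$ is zero, and
$$p\,\langle T_iz,z\rangle=\|z\|^2.$$
In particular, if $K_{p,m}(N)\neq 0$, then $p\tau\geq 1$ for some non-Cartan eigenvalue $\tau$ of $T$.
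\end{lem}

\begin{proof}
On antisymmetric tensors, the Koszul differential is a nonzero multiple of the multiplication of any one copy of $V$ with $N_m$. This gives the first assertion. For the same reason, the incoming differential is a multiple of the orthogonal projection from $\wedge^{p+1}V\otimes N_{m-1}$ to $V^{\otimes p}\otimes N_m$, inside $V^{\otimes (p+1)}\otimes N_{m-1}$. Hence $z$ is orthogonal to $\wedge^{p+1}V\otimes N_{m-1}$. Since $z$ is antisymmetric in the first $p$ factors, this means that
$$z=\sum_{i=1}^p\sigma_{i,p+1}z,$$
where $\sigma_{ij}$ is a transposition of factors. We take the product with $z$ and observe that the $p$ numbers $\langle\sigma_{i,p+1}z,z\rangle=\langle T_iz,z\rangle$ are equal.
\end{proof}

We denote by $N\circ N'=\bigoplus_mN_m\otimes N'_m$ the Segre product of two graded modules. If $N$ and $N'$ are as above for groups $G$ and $G'$, then so is $N\circ N'$ for $G\times G'$, and its operator is $T\otimes T'$.

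\subsection{The eigenvalues for Schur powers}

Let $G=\GL(W)$ and $V=\wedge^kW$. Assume that $N_m=S^{\kappa}W$, where $\kappa=(\kappa_1,\ldots,\kappa_k)$ and $\kappa_k\geq 1$. By the Pieri rule, $V\otimes N_m$ is multiplicity free. Each component is obtained by choosing a subset $I\subset\{1,\ldots,k\}$, of cardinality $l$ say, and adding to $\kappa$ one box in each of the rows $1,\ldots,k+l$ which is not in $I$. The Cartan component corresponds to $I=\emptyset$.

\begin{prop}\label{schur}
The eigenvalue of $T$ on the component corresponding to $I$ is
$$\tau_I=\frac{(-1)^l\,l!}{\prod_{i\in I}(\kappa_i+k-i)}.$$
Hence every non-Cartan eigenvalue satisfies $|\tau|\leq 1/\kappa_k$. If it is positive, then $k\geq 2$ and
$$\tau\leq \frac{2}{\kappa_k(\kappa_{k-1}+1)}.$$
\end{prop}

\begin{proof}
We use a Wick computation of the kind which occurs in the theory of Capelli identities (see \cite{Ok}). Consider
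$$A=\C[x_{ac}]=\Sym(W\otimes\C^k)=\bigoplus_{\kappa}A_{\kappa},\qquad A_{\kappa}=S^{\kappa}W\otimes S^{\kappa}\C^k,$$
with the Hermitian product for which $\partial_{ac}$ is adjoint to $x_{ac}$. Let $e_J$ be the standard basis of $\wedge^kW$ and let $\Delta_J$ be the corresponding maximal minors of $(x_{ac})$. The map $e_J\otimes f\mapsto \Delta_Jf$ sends $V\otimes A_{\kappa-(1^k)}$ onto $A_{\kappa}$, and is a multiple of the Cartan projection on the $\GL(W)$-factors. Its adjoint is $f\mapsto\sum_Je_J\otimes\Delta_J(\partial)f$. Therefore the self-adjoint operator
$$\widetilde T(e_J\otimes f)=\sum_{J'}e_{J'}\otimes \Delta_J\,\Delta_{J'}(\partial)f$$
restricts on $V\otimes A_{\kappa}$ to a positive multiple of $T\otimes\mathrm{id}$.

Let $E_{ba}^{(s)}$ be a matrix unit acting on the $s$-th factor of $W^{\otimes k}$, and let $\Pi$ be the projector onto $\wedge^kW$. On $W^{\otimes k}\otimes A$, define
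\begin{align*}
\Omega_s&=\sum E^{(s)}_{ba}\otimes x_{ac}\partial_{bc},\\
D_s&=\sum E^{(1)}_{b_1a_1}\cdots E^{(s)}_{b_sa_s}\otimes x_{a_1c_1}\cdots x_{a_sc_s}\partial_{b_1c_1}\cdots\partial_{b_sc_s},
\end{align*}
where we sum over all the indices $a$, $b$, $c$. Expanding the minors gives $\widetilde T=\Pi D_k\Pi$. Moving the derivatives to the right gives
$$D_{s-1}\Omega_s=D_s+\sum_{t<s}\sigma_{ts}D_{s-1}.$$
As $\Pi\sigma_{ts}=-\Pi$, we get $\Pi D_s=\Pi D_{s-1}(\Omega_s+s-1)$. Thus $\widetilde T=\Pi\,\Omega_1(\Omega_2+1)\cdots(\Omega_k+k-1)\Pi$. The $\Omega_s$ are self-adjoint. Taking the adjoint and then reversing the order of the $k$ copies of $W$, we obtain
$$\widetilde T=\Pi\,(\Omega_1+k-1)(\Omega_2+k-2)\cdots\Omega_k\,\Pi.$$

Let $X_s=\Omega_s+\sum_{t<s}\sigma_{ts}$ be the Jucys--Murphy operators. On a tensor which is antisymmetric in the first $s$ factors, $X_s+k-1$ acts as $\Omega_s+k-s$, and the result is antisymmetric in the first $s-1$ factors. Hence
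$$\widetilde T=\Pi\,(X_1+k-1)\cdots(X_k+k-1)\,\Pi.$$
If $W^{\otimes k}\otimes S^{\kappa}W$ is decomposed by adding one box at a time, then $X_s$ acts by the content of the $s$-th added box, that is, its column index minus its row index. The box added in a row $i\leq k$ has content $\kappa_i+1-i$, and the other boxes have contents $-k,\ldots,-k-l+1$. So $\widetilde T$ acts by
$$(-1)^l\,l!\prod_{i\leq k,\ i\notin I}(\kappa_i+k-i).$$
Dividing by the value for $I=\emptyset$, we get the formula. The estimates follow because the $\kappa_i+k-i$ are distinct positive integers, of which the two smallest are $\kappa_k$ and $\kappa_{k-1}+1$.
\end{proof}

\subsection{Highest weight vectors}\label{hwv}

In this subsection $G/P$ is a Grassmannian or one of the varieties in Theorem \ref{hermitian}, and $\mathfrak g$ is the corresponding simple Lie algebra. Let $\gamma$ be the simple root defining $P$ and let $\omega$ be the associated fundamental weight. We have $\mathfrak g=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n$, where $\mathfrak l$ is the Levi subalgebra and $\mathfrak n$ is abelian. We give the long roots squared length $2$, so that $(\omega,\alpha)=1$ for each root $\alpha$ of $\mathfrak n$. For these roots we choose root vectors $e_{\alpha}\in\mathfrak n$ and $f_{\alpha}\in\mathfrak n^-$ which are adjoint to each other and satisfy $(e_{\alpha},f_{\alpha})=1$. Sums over $\alpha$ run over the roots of $\mathfrak n$.

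Let $x$ be a unit highest weight vector of $V=V_{\omega}$. We have $V=\bigoplus_{r\geq 0}V[r]$, where $V[r]=(\mathfrak n^-)^rx$, and we call $r$ the \emph{depth}. Each nonzero $V[r]$ is an irreducible $\mathfrak l$-module (see \cite{LM}). It is $\wedge^r\C^{k*}\otimes\wedge^r\C^{n-k}$ for $\Gr(k,n)$, it is $S^{(2^r)}\C^n$ for a Lagrangian Grassmannian, and it is $\wedge^{2r}\C^n$ for a spinor variety. In the exceptional cases the decompositions are $27=1+16+10$ and $56=1+27+27+1$.

The operator $\sum f_{\alpha}e_{\alpha}$ commutes with $\mathfrak l$. Thus it acts on $V[r]$ by a scalar $c_r$, which is positive for $r\geq 1$. If $\omega-\beta$ is the highest weight of $V[r]$, the formula for the Casimir operator gives
$$c_r=(\omega+\rho,\beta)-\tfrac12(\beta,\beta).$$
For $r=1$ we have $\beta=\gamma$ and $c_1=1$. For $r=2$, $\beta$ is the sum of two orthogonal long roots, namely $\gamma$ and the highest root of a subdiagram of type $C_2$, $D_4$, $D_5$, or $D_6$ in the four cases of Theorem \ref{hermitian}. Hence $c_2=(\rho,\beta)=3,6,8,10$, which is the number $c$. For Grassmannians we have $c_r=r^2$.

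Consider now $V^{\otimes p}\otimes V_{m\omega}$, where the last factor has index $0$. Let $d_i$ be the operator which multiplies by the depth of the $i$-th factor. Put
$$\Psi_{ji}=\sum_{\alpha}e_{\alpha}^{(j)}f_{\alpha}^{(i)},\qquad h_i=m(\omega,\omega)-\sum_a y_a^{(i)}(y^a)^{(0)},$$
where $y_a$ and $y^a$ are dual bases of $\mathfrak g$. The operator $h_i$ is equivariant, and it vanishes on the Cartan component of the factors $i$ and $0$. The \emph{leading coefficient} of a tensor is its coefficient in $V^{\otimes p}$ along the highest weight vector $x^m$ of $V_{m\omega}$. The last formula of the next lemma is a form of the recursion in \cite{ABRR}.

\begin{lem}\label{leading}
Let $z\in V^{\otimes p}\otimes V_{m\omega}$ be a highest weight vector and let $\xi$ be its leading coefficient. Then $\xi$ is a nonzero highest weight vector for $\mathfrak l$, and $e_{\gamma}^{m+1}\xi=0$. The leading coefficient of $h_iz$ is
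$$\Big(md_i+c_{d_i}+\sum_{1\leq j\leq p,\ j\neq i}\Psi_{ji}\Big)\xi.$$
\end{lem}

\begin{proof}
On $z$, the action of a raising operator through the factor $0$ is opposite to its action through $V^{\otimes p}$. The lowering operators generate $V_{m\omega}$ from $x^m$, so $\xi$ determines $z$. The vector $x^m$ is killed by the lowering operators of $\mathfrak l$ and by $f_{\gamma}^{m+1}$. By adjunction, $\xi$ is killed by the raising operators of $\mathfrak l$ and by $e_{\gamma}^{m+1}$.

We split $\sum y_a^{(i)}(y^a)^{(0)}z$ into three parts. The part coming from $\mathfrak l$ has leading coefficient $m((\omega,\omega)-d_i)\xi$. The part $\sum e_{\alpha}^{(i)}f_{\alpha}^{(0)}z$ has leading coefficient zero. Finally,
$$\sum_{\alpha} f_{\alpha}^{(i)}e_{\alpha}^{(0)}z=-\sum_{j=1}^p\sum_{\alpha} f_{\alpha}^{(i)}e_{\alpha}^{(j)}z=-\Big(c_{d_i}+\sum_{j\neq i}\Psi_{ji}\Big)z.$$
Adding the three contributions gives the formula.
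\end{proof}

Taking $p=1$, we see that $V\otimes V_{m\omega}$ has at most one component for each depth $l$. We call it the component of \emph{level} $l$. The operator $h_1$ acts on it by $ml+c_l$, and level $0$ is the Cartan component.

\begin{prop}\label{levels}
For $N=R(\omega)$ and $m\geq 1$, the eigenvalue of $T$ on the component of level $l$ of $V\otimes V_{m\omega}$ is
$$\tau_l=(-1)^l\prod_{r=1}^l\frac{c_r}{c_r+(m-1)r}.$$
Hence every non-Cartan eigenvalue satisfies
$$|\tau|\leq\frac1m\qquad\text{and}\qquad\tau\leq \frac{c_2}{m(2m+c_2-2)}.$$
\end{prop}

\begin{proof}
Let $z$ be a highest weight vector of level $l$, with leading coefficient $v\in V[l]$. We regard $z$ as an element of $V\otimes V\otimes V_{(m-1)\omega}$ and write its leading coefficient there as $\sum_{r=0}^lZ_r$, with $Z_r\in V[l-r]\otimes V[r]$. Then $Z_0=v\otimes x$. Comparing the leading coefficients in $Tz=\tau_lz$, we find that $Z_l=\tau_l\,x\otimes v$.

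Since $h_2z=0$, Lemma \ref{leading} gives $((m-1)r+c_r)Z_r=-\Psi_{12}Z_{r-1}$ for $1\leq r\leq l$. Since $\mathfrak n$ is abelian,
$$\langle\Psi_{12}^l(v\otimes x),x\otimes v\rangle=\sum_{\alpha_1,\ldots,\alpha_l}\|e_{\alpha_l}\cdots e_{\alpha_1}v\|^2=c_1\cdots c_l\,\|v\|^2.$$
These two identities give the formula. The estimates hold because each factor of the product is at most $1$ and $\tau_1=-1/m$.
\end{proof}

\section{Rational homogeneous varieties}

\subsection{Comparison of syzygies}

We will use twice the following consequence of the hyperhomology spectral sequence. If $F_{\bullet}\rightarrow N$ is a resolution by graded $\Sym V$-modules, then
\begin{equation}\label{resolution}
K_{p,q}(N)\neq 0\quad\Longrightarrow\quad K_{p-i,q+i}(F_i)\neq 0\ \text{ for some }i\geq 0.
\end{equation}
Let $B$ be a standard graded algebra and let $V\rightarrow B_1$ be a surjection with kernel $U$. The Koszul homology of $B$ over $\Sym V$ is the tensor product of $\wedge^{\bullet}U$ with its Koszul homology over $\Sym B_1$. So the place where a row begins does not depend on $V$.

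\begin{lem}\label{comparison}
Let $B$ be a graded quotient algebra of $R(\lambda)$. Assume that $B$ has a resolution over $R(\lambda)$ whose $i$-th term is a finite direct sum of modules $R(\lambda;\mu)(-a)$ with $a\leq i$. If $K_{p,q}(B)\neq 0$, then $K_{p',q}(R(\lambda))\neq 0$ for some $p'\leq p$.
\end{lem}

\begin{proof}
We first recall why $R(\lambda;\mu)$ has a linear free resolution over $R(\lambda)$. The bigraded algebra
\begin{equation}\label{multicone}
C=\bigoplus_{a,b\geq 0}V_{a\lambda+b\mu}
\end{equation}
is Koszul (see \cite{IM} or \cite[Theorem 3.5.3]{BK}). An algebra retract of a Koszul algebra has a linear resolution over it \cite[Proposition 1.4]{OHH}. We apply this to the retract $R(\lambda)$ of $C$. It follows that the ideal $\bigoplus_{b\geq 1}C_{a,b}$ has a resolution whose $i$-th term is a sum of modules $C(-a,-b)$ with $b\geq 1$ and $a+b=i+1$. The part of second degree $1$ of this resolution is a linear free resolution of $R(\lambda;\mu)$ over $R(\lambda)$.

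The hypothesis now implies that $\Tor_j^{R(\lambda)}(B,\C)$ lives in degrees at most $j$. Thus the $j$-th term of the minimal free resolution of $B$ over $R(\lambda)$ is a sum of copies of $R(\lambda)(-j)$. By (\ref{resolution}), we have $K_{p-j,q}(R(\lambda))\neq 0$ for some $j$.
\end{proof}

\begin{prop}\label{segre}
Let $\lambda_1,\ldots,\lambda_r$ be dominant weights. If $K_{p,q}(R(\lambda_1+\cdots+\lambda_r))\neq 0$, then $K_{p',q}(R(\lambda_1)\circ\cdots\circ R(\lambda_r))\neq 0$ for some $p'\leq p$.
\end{prop}

\begin{proof}
We first treat two weights $\lambda$ and $\mu$, by the method of diagonals of \cite{CHTV}. Let $A=R(\lambda)$ and $B=R(\mu)$, and let $C$ be as in (\ref{multicone}). We have just seen that $\Tor_i^A(C,\C)$ is concentrated in first degree $i$. The spectral sequence
$$\Tor_j^B(\Tor_i^A(C,\C),\C)\Longrightarrow \Tor_{i+j}^{A\otimes B}(C,\C)$$
shows that $\Tor_i^{A\otimes B}(C,\C)$ lives in first degrees at most $i$. By symmetry the same holds for the second degree. Hence the $i$-th term of the minimal free resolution of $C$ over $A\otimes B$ is a sum of modules $A(-a)\otimes B(-b)$ with $a,b\leq i$.

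We keep the bidegrees $(m,m)$. This gives a resolution of $R(\lambda+\mu)$ over $A\circ B$, which is the ring of the weight $(\lambda,\mu)$ of $G\times G$. If $a\geq b$, the diagonal part of $A(-a)\otimes B(-b)$ is
$$R\big((\lambda,\mu);(0,(a-b)\mu)\big)(-a),$$
and the case $a\leq b$ is symmetric. So Lemma \ref{comparison} applies.

In general, we apply the case of two weights to the group $G^{r-1}$ and to the weights $(\lambda_1,\ldots,\lambda_{r-1})$ and $(0,\ldots,0,\lambda_r)$. We then conclude by induction on $r$.
\end{proof}

\subsection{The classical types}\label{list}

We regard $\Gr(k,n)$ as the variety of $k$-dimensional quotients of $W$, with tautological sequence $0\rightarrow\cR\rightarrow W\otimes\cO\rightarrow\cQ\rightarrow 0$. The symplectic Grassmannian $\SGr(k,n)$, with $n\geq 2k$ even, is the zero locus of a regular section of $\wedge^2\cQ$. The orthogonal Grassmannian $\OGr(k,n)$, with $n\geq 2k+1$, is the zero locus of a regular section of $S^2\cQ$. The section rings of $\det\cQ$ on these three kinds of varieties will be called \emph{Pl\"ucker rings}.

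The ring $R(\lambda)$ is a Pl\"ucker ring for the following weights (see for instance \cite[Section 3]{J}):
\begin{itemize}
\item in types $A_n$ and $C_n$, all fundamental weights;
\item in type $B_n$, the weights $\omega_1,\ldots,\omega_{n-1}$ and $2\omega_n$;
\item in type $D_n$, the weights $\omega_1,\ldots,\omega_{n-2}$ and $\omega_{n-1}+\omega_n$, as well as $2\omega_{n-1}$ and $2\omega_n$, for which the variety is isomorphic to $\OGr(n-1,2n-1)$.
\end{itemize}
Every dominant weight of a classical group which is not a spin weight is a sum of weights from this list. For the remaining fundamental weights, $R(\lambda)$ is the ring of a spinor variety in its minimal embedding.

\subsection{Type $G_2$}

One fundamental weight of $G_2$ gives the quadric $\OGr(1,7)$. The other gives the zero locus $Y\subset\Gr(2,7)$ of a regular section of $\cR(1)$, with the Pl\"ucker polarization (see \cite[Subsection 3.4]{J}). Let $R_Y$ and $R_{\Gr}$ be the rings of $Y$ and of $\Gr(2,7)$.

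\begin{lem}\label{G2}
Let $\lambda'$ be a dominant weight of any semisimple group. If $K_{p,q}(R_Y\circ R(\lambda'))\neq 0$, then $K_{p',q}(R_{\Gr}\circ R(\lambda'))\neq 0$ for some $p'\leq p$.
\end{lem}

\begin{proof}
Let $m\geq 0$. For $1\leq i\leq 5$, the $i$-th term of the Koszul resolution of $\cO_Y(m)$ is $\wedge^{5-i}\cR\otimes\cO(t)$ with $t=m+1-i$. Its weight is $(t,t,1^{5-i},0^i)$. After adding $(6,5,\ldots,0)$, the entries are $t+6$, $t+5$, and the elements of $\{0,\ldots,5\}\setminus\{i\}$. As $t+5\geq 1$, either the weight is dominant or two entries coincide. By Bott's theorem there is no higher cohomology.

Taking sections, we obtain a resolution of $R_Y$ over $R_{\Gr}=R(\omega_2)$ with terms
$$F_0=R(\omega_2),\qquad F_i=R(\omega_2;\omega_{7-i})(-i)\ \ (1\leq i\leq 4),\qquad F_5=R(\omega_2)(-4).$$
Since $R(\omega_2;\mu)(-a)\circ R(\lambda')=R((\omega_2,\lambda');(\mu,a\lambda'))(-a)$, Lemma \ref{comparison} applies to the Segre product of this resolution with $R(\lambda')$.
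\end{proof}

\section{Plethysm}

For a partition $\nu$ with at most $k$ rows, put
$$N^{\nu}=\bigoplus_{m\geq 0}H^0(\Gr(k,n),S^{\nu}\cQ^*\otimes\cO(m))=\bigoplus_{m\geq\nu_1}S^{(m-\nu_k,\ldots,m-\nu_1)}W.$$
This is a shift of a module $R(\omega_k;\mu)$ for $\GL(W)$. Proposition \ref{schur} applies to it in each degree $m>\nu_1$, with $\kappa_k=m-\nu_1$ and $\kappa_{k-1}=m-\nu_2$.

\begin{lem}\label{plethysm}
Every Pl\"ucker ring has a resolution over $\Sym(\wedge^kW)$ whose $j$-th term is a direct sum of modules $N^{\nu}$, where either $\nu_1\leq j$, or $j\geq 1$ and $\nu=(j+1,1^{j-1})$.
\end{lem}

\begin{proof}
For $\Gr(k,n)$ there is only one term, with $j=0$ and $\nu=\emptyset$. In the other cases we use the Koszul resolution of the structure sheaf, and the decompositions in \cite[Proposition 2.3.9]{W}.

The components $S^{\nu}\cQ^*$ of $\wedge^j(\wedge^2\cQ^*)$ are given by partitions of $2j$ with Frobenius coordinates $(a_1,\ldots,a_r\,|\,a_1+1,\ldots,a_r+1)$. For $j\geq 1$, the first hook has $2\nu_1$ boxes and $\nu$ has $\nu_1+1$ rows. Thus $\nu_1\leq j$ and $\nu_1\leq k-1$.

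The components of $\wedge^j(S^2\cQ^*)$ have Frobenius coordinates $(a_1+1,\ldots,a_r+1\,|\,a_1,\ldots,a_r)$. For $j\geq 1$, the first hook has $2\nu_1-2$ boxes and $\nu$ has $\nu_1-1$ rows. Thus $\nu_1\leq k+1$ and $\nu_1\leq j+1$, and $\nu_1=j+1$ only when $\nu$ is the hook $(j+1,1^{j-1})$.

In both cases $\nu_1\leq n-k$. Hence for $m\geq 0$, the last entry of $(m-\nu_k,\ldots,m-\nu_1)$ is at least $-(n-k)$. By Bott's theorem, $S^{\nu}\cQ^*\otimes\cO(m)$ has no higher cohomology. So the twisted Koszul resolutions remain exact on global sections.
\end{proof}

\section{Syzygies of rational homogeneous varieties}

\subsection{Vanishing}

\begin{proof}[Proof of Theorem \ref{classical} (1) and (2)]
For $q\leq 1$ the statements only say that $K_{0,1}=0$, so let $q\geq 2$. By Proposition \ref{segre}, Subsection \ref{list} and Lemma \ref{G2}, we may replace $R(\lambda)$ by a Segre product $R=R_1\circ\cdots\circ R_r$. Here each $R_s$ is a Pl\"ucker ring or the ring of a spinor variety, and the latter does not occur in case (1).

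We resolve each Pl\"ucker ring as in Lemma \ref{plethysm}, and we regard each spinor ring as its own resolution. The Segre product of these complexes is a resolution of $R$. Assume that $K_{p,q}(R)\neq 0$. By (\ref{resolution}), there is a module $N=N^1\circ\cdots\circ N^r$, with $N^s$ a summand of the $j_s$-th term of the $s$-th resolution, such that
$$K_{p-j,m}(N)\neq 0,\qquad\text{where}\quad j=j_1+\cdots+j_r\quad\text{and}\quad m=q+j.$$
If $N^s=N^{\nu}$, put $u_s=m-\nu_1$ and $v_s=m-\nu_2+1$. For a spinor factor, put $u_s=m$. By Lemma \ref{plethysm}, there are two possibilities.
\begin{itemize}
\item[(a)] We have $u_s\geq q$ for all $s$. Then $v_s\geq q+1$ whenever it is defined.
\item[(b)] For one index $t$, we have $j_t=j\geq 1$ and $N^t=N^{(j+1,1^{j-1})}$. Then $u_t=q-1$. We have $v_t=q+2$ if $j=1$ and $v_t=q+j$ if $j\geq 2$, so $v_t\geq q+2$. For $s\neq t$ we have $u_s=q+j\geq q+1$.
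\end{itemize}
All $u_s$ are positive, so $N_{m-1}\neq 0$. Since $(q-1)(q+1)+1=q^2$ and $\frac12(q-1)(q+2)+1=\binom{q+1}{2}$, in both cases we have
\begin{equation}\label{numerics}
j+u_su_{s'}\geq q^2\quad(s\neq s'),\qquad j+\frac{u_sv_s}{2}\geq\binom{q+1}{2}.
\end{equation}

By Lemma \ref{harmonic}, the operator $T$ of $N$ in degree $m$ has a positive non-Cartan eigenvalue $\tau$ with $p\geq j+1/\tau$. We can write $\tau=\tau^1\cdots\tau^r$, where $\tau^s$ is either the Cartan eigenvalue $1$ or a non-Cartan eigenvalue of the $s$-th factor, and at least one of them is non-Cartan. We apply Propositions \ref{schur} and \ref{levels}.

If two factors $s\neq s'$ are non-Cartan, then $\tau\leq 1/(u_su_{s'})$, and $p\geq q^2\geq\binom{q+1}{2}$ by (\ref{numerics}). If the only non-Cartan factor comes from a Pl\"ucker ring $R_s$, then $\tau\leq 2/(u_sv_s)$, and again $p\geq\binom{q+1}{2}$. This proves (1). If the only non-Cartan factor is a spinor ring, then $c_2=6$ and $p\geq m(m+2)/3\geq q(q+2)/3$. As $\binom{q+1}{2}\geq q(q+2)/3$, this proves (2).

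The section ring of a Schubert variety is a quotient of $R(\lambda)$ and has a linear resolution over it (see \cite{IM} or \cite[Theorem 3.5.3]{BK}). So Lemma \ref{comparison} gives the statement on Schubert varieties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hermitian}]
By Proposition \ref{segre}, it is enough to consider Segre powers of $R(\omega)$. By Proposition \ref{levels}, a non-Cartan eigenvalue of such a power in degree $q$ is at most
$$\max\Big\{\frac1{q^2},\ \frac{c}{q(2q+c-2)}\Big\}=\frac{c}{q(2q+c-2)}.$$
Lemma \ref{harmonic} gives the vanishing.

Let $L$ generate the Picard group and let $-K_X=\iota L$. Then $R_L$ is Gorenstein, and its last syzygy lies at $(p,q)=(\codim X,\dim X+1-\iota)$. The following examples give equality.
\begin{center}
\begin{tabular}{l|c|c|c|c|c}
$X$&$\dim X$&$h^0(L)$&$\iota$&$c$&$(p,q)$\\ \hline
$C_3/P_3$&6&14&4&3&$(7,3)$\\
$D_5/P_5$&10&16&8&6&$(5,3)$\\
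$D_6/P_6$&15&32&10&6&$(16,6)$\\
$E_6/P_1$&16&27&12&8&$(10,5)$\\
$E_7/P_7$&27&56&18&10&$(28,10)$
\end{tabular}
\end{center}
\end{proof}

\subsection{Nonvanishing}\label{levi}

Let $J$ be a set of simple roots. We grade the weight spaces of $V_{m\lambda}$ by giving the weight $m\lambda-\sum n_{\alpha}\alpha$ the degree $\sum_{\alpha\notin J}n_{\alpha}$. This is a nonnegative grading of $R(\lambda)$. Its part of degree zero is the ring $R^J(\lambda)$ of the Levi subgroup attached to $J$. Hence $K_{p,q}(R^J(\lambda))$ is the part of degree zero of $K_{p,q}(R(\lambda))$. The simple raising operators outside $J$ lower the degree, so highest weight vectors of the former are highest weight vectors of the latter.

We also recall the syzygies of $\Gr(2,n')$ from \cite{JPW} (see \cite[Section 6.4]{W}). For $1\leq q\leq n'-3$,
\begin{equation}\label{pfaffian}
K_{p,q}(\Gr(2,n'),\cO(1))\neq 0\quad\Longleftrightarrow\quad\binom{q+1}{2}\leq p\leq\binom{q+1}{2}+q(n'-q-3).
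\end{equation}
The first group in the $q$-th row is $S^{(q^{q+3})}\C^{n'}$.

\begin{proof}[Proof of Theorem \ref{classical} (3) and of Theorem \ref{grass} (1) and (3)]
The first statement follows from (\ref{pfaffian}) with $n'=q+3$. Theorem \ref{grass} (1) is a special case of Theorem \ref{classical} (1), and it gives the upper bound in Theorem \ref{grass} (3).

For the lower bound, we use the Levi subvariety $\Gr(2,n-k+2)$. Let $1\leq p\leq\binom{n-k}{2}$ and let $q$ be the largest integer with $\binom{q+1}{2}\leq p$. If $q\leq n-k-2$, then $p\leq\binom{q+1}{2}+q$ lies in the range (\ref{pfaffian}). Otherwise $q=n-k-1$ and $p=\binom{q+1}{2}$, which also lies in this range. Finally, the upper end of the range is at least $n-k-1$ for every $1\leq q\leq n-k-1$. This gives the assertion for $p<n-k$.
\end{proof}

\subsection{The first syzygies in a row}

\begin{proof}[Proof of Theorem \ref{grass} (2)]
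Let $q\geq 5$ and $p=\binom{q+1}{2}$. If $q<n-k$, then $X$ contains the Levi subvariety $\Gr(2,q+3)$. If $q<k$, it contains the Levi subvariety $\Gr(q+1,q+3)$. By Subsection \ref{levi}, their last syzygies generate the two summands in the statement. We have to show that there is nothing else.

We use the notation of Subsection \ref{hwv}, with $V=\wedge^kW$ and $c_r=r^2$. Let $z\in\wedge^pV\otimes V_{q\omega}$ be a highest weight vector of $\cH$. By Proposition \ref{levels},
$$\tau_l=(-1)^l\binom{q+l-1}{l}^{-1}.$$
Thus $\tau_2=1/p$, and all other non-Cartan eigenvalues are smaller. Lemma \ref{harmonic} forces $z$ to have level $2$ in the factors $i$ and $0$, for every $i$. Therefore $h_iz=(2q+4)z$. By Lemma \ref{leading}, the leading coefficient $\xi\in\wedge^pV$ of $z$ satisfies
\begin{equation}\label{equation}
\Big(qd_i+d_i^2-2q-4+\sum_{j\neq i}\Psi_{ji}\Big)\xi=0\qquad(1\leq i\leq p).
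\end{equation}
We determine $\xi$ in three steps.

\medskip
\noindent\emph{Step 1. We have $\xi\in\wedge^pV[2]$.}

The operator $\Psi_{ji}$ raises the depth of the $i$-th factor. Let $d$ be the smallest depth of this factor which occurs in $\xi$. Then (\ref{equation}) gives $qd+d^2=2q+4$, so $d=2$. Hence all factors of $\xi$ have depth at least $2$.

Let $e'_{\alpha}$ be the operator which is equal to $e_{\alpha}$ in depths at least $3$ and is zero on $V[2]$. For $i\neq j$, the $j$-th factor of $e_{\alpha}^{(i)}\xi$ has depth at least $2$, while that of $(e_{\alpha}-e'_{\alpha})^{(j)}\xi$ has depth $1$. Using this also with $i$ and $j$ exchanged, we get
$$\langle\Psi_{ji}\xi,\xi\rangle=\sum_{\alpha}\langle e_{\alpha}^{(j)}\xi,e_{\alpha}^{(i)}\xi\rangle=\sum_{\alpha}\langle e_{\alpha}'^{(j)}\xi,e_{\alpha}'^{(i)}\xi\rangle.$$
Let $\xi_{i,d}$ be the part of $\xi$ whose $i$-th factor has depth $d$. Then
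$$\sum_{i\neq j}\langle\Psi_{ji}\xi,\xi\rangle=\sum_{\alpha}\Big\|\sum_ie_{\alpha}'^{(i)}\xi\Big\|^2-\sum_i\sum_{d\geq 3}d^2\|\xi_{i,d}\|^2.$$
We take the product of (\ref{equation}) with $\xi$ and sum over $i$. This gives
$$0\geq\sum_i\sum_{d\geq 3}(qd-2q-4)\|\xi_{i,d}\|^2.$$
The coefficients are at least $q-4>0$. So $\xi_{i,d}=0$ for $d\geq 3$.

\medskip
Let $w_1,\ldots,w_n$ be the standard basis of $W$. Let $A$ have the ordered basis $w_k^*,\ldots,w_1^*$ and let $B$ have the ordered basis $w_{k+1},\ldots,w_n$. Up to a character, $V[r]=\wedge^rA\otimes\wedge^rB$, and $\xi$ is a highest weight vector for $\GL(A)\times\GL(B)$. The basis vectors of $V[2]$ are indexed by symbols $(I|J)$, where $I$ and $J$ are two-element sets of indices. Put
$$\delta\big((I|J),(I'|J')\big)=|I\setminus I'|+|J\setminus J'|.$$
A \emph{move} replaces an element of $I$, or of $J$, by a smaller positive integer which is not in that set. The number of moves from $(I|J)$ is
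$$\hgt(I|J)=\sum_{a\in I}a+\sum_{b\in J}b-6.$$
Let $\mathfrak a$ be a set of $p$ symbols whose wedge product occurs in $\xi$ with nonzero coefficient.

\medskip
\noindent\emph{Step 2. The set $\mathfrak a$ is closed under moves, and $\delta\leq 2$ on $\mathfrak a$.}

By Step 1, equation (\ref{equation}) becomes $\sum_{j\neq i}\Psi_{ji}\xi=0$. The terms of this sum have different multi-depths, so $\Psi_{ji}\xi=0$ for all $i\neq j$. On $V[2]\otimes V[2]$, the operator $\Psi_{12}$ is, up to sign, the tensor product of the natural surjection
$$\wedge^2A\otimes\wedge^2A\rightarrow A\otimes\wedge^3A,$$
whose kernel is $S^{(2,2)}A$, with the same map for $B$. So its kernel on $\wedge^2V[2]$ is
$$\big(S^{(2,2)}A\otimes S^{(2,1,1)}B\big)\oplus\big(S^{(2,1,1)}A\otimes S^{(2,2)}B\big).$$
On $\wedge^2A\otimes\wedge^2A$, the Casimir tensor $\sum E_{ab}\otimes E_{ba}$ of $\mathfrak{gl}(A)$ acts by $2$ on $S^{(2,2)}A$ and by $0$ on $S^{(2,1,1)}A$. Hence the Casimir tensor $\Theta_{ij}$ of $\mathfrak{gl}(A)\oplus\mathfrak{gl}(B)$, acting on the factors $i$ and $j$, satisfies $\Theta_{ij}\xi=2\xi$.

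We now follow Kostant's argument on abelian ideals \cite{K2}. Let $\eta_1,\ldots,\eta_p$ be the weights of the elements of $\mathfrak a$ and let $\eta_0$ be the weight of $(12|12)$. Let $\rho'$ be the half sum of the positive roots of $\mathfrak{gl}(A)\oplus\mathfrak{gl}(B)$. We have
$$(\eta_i,\eta_j)=4-\delta(\eta_i,\eta_j),\qquad(\eta_0-\eta_i,\rho')=\hgt(\eta_i).$$
We compute in two ways the Casimir operator on the highest weight vector $\xi$, of weight $\eta=\sum\eta_i$. This gives $(\eta,\eta+2\rho')=p(\eta_0,\eta_0+2\rho')+4\binom p2$, that is,
$$\sum_{i<j}\big(2-\delta(\eta_i,\eta_j)\big)=\sum_i\hgt(\eta_i).$$
Let $M$ be the number of pairs in $\mathfrak a$ with $\delta=1$. The left-hand side is at most $M$, with equality only if $\delta\leq 2$ on $\mathfrak a$. In a pair with $\delta=1$, exactly one symbol is obtained from the other by a move. So the right-hand side is at least $M$, with equality only if $\mathfrak a$ is closed under moves. Both equalities must hold.

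\medskip
\noindent\emph{Step 3. There are only two possibilities for $\mathfrak a$.}

Call $(I|J)$ \emph{special} if $1\in I$ and $1\in J$. The operator $e_{\gamma}=E_{k,k+1}$ sends the special basis vectors of $V[2]$, up to sign, to distinct basis vectors of $V[1]$. It kills the other basis vectors of $V[2]$, and $e_{\gamma}^2=0$ on $V$. So a monomial occurring in the expansion of $e_{\gamma}^{q+1}\xi$ determines the monomial of $\xi$ from which it comes, and there are no cancellations. Since $e_{\gamma}^{q+1}\xi=0$ by Lemma \ref{leading}, the set $\mathfrak a$ has at most $q$ special elements.

Suppose that $\mathfrak a$ contains a symbol with $I\neq\{1,2\}$ and a symbol with $J\neq\{1,2\}$. By Step 2 it contains $(12|12)$, $(13|12)$ and $(12|13)$. It cannot contain $(12|34)$, since $\delta((12|34),(13|12))=3$. Similarly it cannot contain $(34|12)$. As $\mathfrak a$ is closed under moves, both $I$ and $J$ meet $\{1,2\}$ for every $(I|J)\in\mathfrak a$. Replacing $2$ by $1$ in each of the two sets which does not contain $1$, we map $\mathfrak a$ to its set of special elements. The fibers have at most $4$ elements, and those over $(12|12)$, $(13|12)$ and $(12|13)$ have at most $1$, $2$ and $2$ elements. Hence
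$$\binom{q+1}{2}=p\leq 4(q-3)+5,$$
or $q^2-7q+14\leq 0$. This is impossible.

Assume therefore that $I=\{1,2\}$ for all elements of $\mathfrak a$. If an index $b\geq q+2$ occurred in some $J$, then $\mathfrak a$ would contain the $b-1>q$ special symbols $(12|12),\ldots,(12|1b)$. So all the sets $J$ are contained in $\{1,\ldots,q+1\}$. As $p=\binom{q+1}{2}$, every two-element subset occurs. In this case $q<n-k$, and $z$ has weight $((p+q)^{k-2},q^{q+3})$.

In the same way, if $J=\{1,2\}$ for all elements of $\mathfrak a$, then $I$ runs over the two-element subsets of $\{1,\ldots,q+1\}$. In this case $q<k$, and $z$ has weight $((p+q)^{k-q-1},p^{q+3})$.

These two weights are different, so $\xi$ is a multiple of one of the two monomials. Since $\xi$ determines $z$, each weight occurs at most once among the highest weights of $\cH$, and no other weight occurs.
\end{proof}

\begin{rema}\label{sporadic}
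The ring of $\Gr(3,6)$ is Gorenstein of codimension $10$ and regularity $4$. Thus $K_{10,4}\neq 0$, although neither summand of Theorem \ref{grass} (2) is present. So the inequality $q-4>0$ used in Step 1 reflects an actual exception.
\end{rema}

\end{document}
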